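# Counterexamples to the Hermite ring conjecture and to Yengui's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every $d\ge p$ we give an explicit normal Noetherian local domain $R_0$, of characteristic $p$ and dimension $d$, such that $R_0[T]$ has a non-free stably free module of rank $d$. This disproves the Hermite ring conjecture. We also construct a local domain $R$ of Krull dimension one such that $R[X_1,\dots,X_{d+1}]$ has such a module. This disproves a conjecture of Yengui. Both results follow from one theorem about $R$, a ring built to satisfy the Coquand–Lombardi identities for Krull dimension while retaining the poles of a differential form.

## 1. Introduction

All rings are commutative. A row is *unimodular* if its entries generate the unit ideal, and *completable* if it is the first row of an invertible matrix. The kernel of a unimodular row of length $d+1$ is stably free of rank $d$, and it is free exactly when the row is completable. A ring is *Hermite* if its finitely generated stably free modules are free. Local rings are Hermite.

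**Hermite ring conjecture** (see [La, Ch. V, §3]). If $R$ is Hermite, then so is $R[T]$.

**Yengui's conjecture** [Y2, Conjecture 8]. For any ring $R$ of finite Krull dimension, finitely generated stably free $R[X_1,\dots,X_m]$-modules of rank $>\dim R$ are free.

Abedelfatah [Ab] conjectured the analogue of the second statement for Laurent polynomial rings.

### Previous results

For Noetherian $R$, the second statement is a theorem of Suslin [S1]. Results in smaller rank have required inverting a factorial. Rao [R1] proved that if $R$ is Noetherian local of dimension $d$ and $d!$ is invertible, then unimodular rows of length $d+1$ over $R[T]$ are completable. He also treated length three in dimension three when $2$ is invertible [R2]. Roitman [Ro] treated ranks $\ge d/2+1$ in positive characteristic prime to $d!$. Garg and Gupta [GG] recently extended Rao's first theorem to graded subalgebras of $R[T]$.

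Without Noetherian hypotheses, Yengui's conjecture was known for $m=0$ [He, CLQ], for $\dim R=0$ [BC], and for $m=1$ [Y1, Y2]. The case $m=1$ gives the Hermite ring conjecture in dimension at most one. Further one-variable results are in [Ab, Gu]. In a related direction, Kelly [Ke] recently found one-dimensional local domains with nonzero $K$-groups in arbitrarily negative degrees. I know of no earlier counterexample to either conjecture.

### New results

Throughout, $p$ is a prime and $d\ge p$. Put
$$f(x_1,\dots,x_d)=x_1\cdots x_d\,(x_1+\dots+x_d).$$

**Theorem A.** *Let $a_1,\dots,a_d,b$ be indeterminates, and let $R_0$ be the local ring at the origin of*
$$\mathbb F_p(a_1,\dots,a_d,b)[x_1,\dots,x_d,y]\big/\big(y^{d+2}-f(x)\big).$$
*Then $R_0$ is a normal Noetherian local domain of dimension $d$, and the unimodular row*
$$v(T)=\big(T^{d+2}x_1-a_1,\ \dots,\ T^{d+2}x_d-a_d,\ T^{d+1}y-b\big)$$
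*is not completable over $R_0[T]$.*

Thus the Hermite ring conjecture fails in every positive characteristic. For $p=d=2$ it fails in the least possible dimension. Moreover, the conclusion of Rao's theorem [R1] fails for every pair $(p,d)$ that its hypothesis excludes.

**Theorem B.** *There is a local domain $R$ of characteristic $p$ and Krull dimension one such that $R[X_1,\dots,X_{d+1}]$ has a non-free stably free module of rank $d$. The module remains non-free after inverting all the variables.*

So the conjectures of Yengui and Abedelfatah are false, and no function of $\dim R$ can replace their bound on the rank.

These examples do not settle the Bass–Quillen conjecture, since $R_0$ is singular. They also leave open Suslin's question about rows of length $d+1$ over $R[T]$, for local $R$ in which $d!$ is invertible.

### Method

Coquand and Lombardi [CL, §1.3] express Krull dimension through algebraic identities, which they call *collapsus*. In particular, $\dim R\le1$ if and only if for all $r_1,r_2\in R$ there are $m_i\in\mathbb N$ and $c_i\in R$ with
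$$r_1^{m_1}\big(r_2^{m_2}(1+c_2r_2)+c_1r_1\big)=0. \tag{1}$$
The exponents are unconstrained. One can therefore lower the dimension of a ring by adjoining witnesses $c_i$, with exponents so large that a given obstruction survives. Our obstruction is a differential form, and §2 finds exponents for which the witnesses vanish along all its poles.

Section 3 reduces both theorems to the non-completability of one row. Section 4 shows that a completion would put the class of a generic point in the image of a certain combination of Adams operations. Sections 5 and 6 use the form to construct an invariant that detects this class and is multiplied by $d!=0$ under that combination.

Several other ideas are borrowed. Alternating sums of exterior powers as obstructions to completion go back to Suslin [S2]. Testing zero-cycles against forms is due to Mumford [Mu]. Our form is modelled on the one used by Bloch and Esnault [BE]. Controlling $K$-classes by flattening follows Kerz and Strunk [KS]. The row $v(T)$ comes from the Swan–Weibel homotopy trick. Rings of the shape $k+\mathfrak m$ also appear in [Ke].

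## 2. The one-dimensional ring

Let $k=\overline{\mathbb F}_p$ and $F=k(s_1,\dots,s_d)$. Varieties are integral. Put
$$s_0=s_1+\dots+s_d,\qquad y=f(s)=s_0s_1\cdots s_d,\qquad x_i=s_iy\quad(1\le i\le d),$$
$$\omega=\frac{ds_1\wedge\dots\wedge ds_d}{y}.$$

A *divisorial valuation* of $F$ is the valuation $\nu$ of a prime divisor on a normal $k$-variety with function field $F$. The variety is smooth at the generic point of the divisor, so every nonzero $d$-form has an order along $\nu$.

Let $\Delta$ be the set of divisorial valuations along which $\omega$ has a pole. It is nonempty, since it contains the valuation of $s_1=0$ in $\mathbb A^d$. Define
$$\mathcal V=\{h\in F:\nu(h)\ge0\text{ for all }\nu\in\Delta\},\qquad \mathfrak m=y\mathcal V,\qquad R=k+\mathfrak m .$$

**Lemma 2.1.** *Let $\nu\in\Delta$. Then $\nu(y)>0$, and every nonzero $h\in k[s_1,\dots,s_d]$ satisfies*
$$0\le\nu(h)\le(\deg h)\,\nu(y).$$

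*Proof.* A form $d\log h_1\wedge\dots\wedge d\log h_d$ has at most a simple pole along $\nu$: write each $h_i$ as a unit times a power of a uniformizer. Hence, if $g\omega$ is such a form up to sign, then $\nu(g)\ge0$.

For $0\le i\le d$ we have
$$s_i\,\omega=\pm\bigwedge_{0\le j\le d,\ j\ne i}d\log s_j .$$
So $\nu(s_i)\ge0$, which gives the lower bound. The form $ds_1\wedge\dots\wedge ds_d$ is then regular along $\nu$, so $\nu(y)>0$.

We prove the upper bound by induction on $\deg h$. It is clear for constants. Suppose $h'=\partial h/\partial s_i\ne0$ for some $i$. Then
$$d\log h\wedge\bigwedge_{1\le j\le d,\ j\ne i}d\log s_j=\pm\frac{s_0s_ih'}{h}\,\omega .$$
Hence $\nu(h)\le\nu(h')+\nu(s_0s_i)\le\nu(h')+\nu(y)$, and induction applies. If all partial derivatives vanish, then $h$ is the $p$-th power of a polynomial, and induction applies again. ∎

**Proposition 2.2.** *The ring $R$ is a one-dimensional local domain with maximal ideal $\mathfrak m$. It contains $A=k[x_1,\dots,x_d,y]$, and every $\nu\in\Delta$ is positive on $\mathfrak m$.*

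*Proof.* By the lemma, $\mathfrak m$ is an ideal of $\mathcal V$ that contains $y$ and the $x_i$, and each $\nu\in\Delta$ is positive on it. For $c\in k^\times$ and $h\in\mathfrak m$, the element $c+h$ is a unit of $\mathcal V$, and
$$(c+h)^{-1}=c^{-1}-\frac{h}{c(c+h)}\in R .$$
So $R$ is a local domain and is not a field.

We verify (1). If $r_1=0$, take $m_1=1$. If $r_2$ is a unit, take $c_2=-r_2^{-1}$ and $c_1=0$. Otherwise $r_2\in\mathfrak m$ and $r_1=g/h$ with nonzero polynomials $g,h$. Put $N=\deg g$. For all $\nu\in\Delta$,
$$\nu(r_2^{N+1}/r_1)\ge(N+1)\nu(y)-N\nu(y)=\nu(y).$$
Thus $c_1=-r_2^{N+1}/r_1$ lies in $\mathfrak m$, and (1) holds with $m_2=N+1$ and $c_2=0$. ∎

## 3. The main theorem and its consequences

Let $L=k(t_1,\dots,t_d)$ and $K=L(u)$, where $t_1,\dots,t_d,u$ are new indeterminates. Consider the row
$$w=\Big(x_1-t_1y,\ \dots,\ x_d-t_dy,\ \ 1+(u-1)\frac{y}{f(t)}\Big).$$

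**Theorem C.** *The row $w$ is not completable over $R\otimes_kK$.*

The proof occupies §§4–6. We first deduce the other two theorems.

*Proof of Theorem A.* Put $b=f(t)/(1-u)$ and $a_i=t_ib$. Then $K':=\mathbb F_p(a,b)=\mathbb F_p(t,u)$, so the $a_i$ and $b$ are algebraically independent. Let $A'$ be the affine $K'$-algebra in the statement.

Its equation is Eisenstein at $x_1$, so $A'$ is a domain of dimension $d$. The locus $y\neq0$ is isomorphic to an open subset of affine space, with coordinates $x_i/y$. The hypersurface is also smooth at the generic points of $y=0$, because $f$ is a product of distinct linear forms. So $A'$ is normal by Serre's criterion.

Grade $A'$ by $\deg x_i=d+2$ and $\deg y=d+1$. The equation is homogeneous, and $b^{d+2}\ne f(a)$. Hence $v(T)$ is unimodular over $A'[T]$.

The elements $x_i,y$ of §2 satisfy the same equation, which gives a map $A'\to R\otimes_kK$. The rows $v(1)$ and $w$ differ by a matrix in $GL_{d+1}(K')$, because the entries of $w$ are
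$$(x_i-a_i)-t_i(y-b)\qquad\text{and}\qquad -(y-b)/b .$$
By Theorem C, the kernel $P$ of $v(T)$ is not free over $A'[T]$.

By Quillen's patching theorem [Q, proof of Theorem 1], the set
$$\mathfrak q=\{h\in A': P_h\text{ is extended from }A'_h\}$$
is an ideal. Since $P/TP$ is free, "extended" here means "free". So $\mathfrak q$ is proper.

For $c\in K'^\times$, the automorphism $(x_i,y,T)\mapsto(c^{d+2}x_i,c^{d+1}y,T/c)$ fixes $v(T)$, and therefore preserves $\mathfrak q$. As $K'$ is infinite, $\mathfrak q$ is homogeneous. Hence $\mathfrak q\subseteq(x_1,\dots,x_d,y)$. A completion over $R_0[T]$ would give an element of $\mathfrak q$ outside this ideal. ∎

*Proof of Theorem B.* Take $R$ from §2, and name the $d+1$ variables $\sigma_2,\dots,\sigma_d,Z,u$. Put $\varphi=f(1,\sigma_2,\dots,\sigma_d)$ and
$$v'=\big(y-\varphi Zu\,x_1,\ \ x_2-\sigma_2x_1,\ \dots,\ x_d-\sigma_dx_1,\ \ 1+(u-1)\varphi^d(Zu)^{d+1}y\big).$$

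This row is unimodular over $A[\sigma,Z,u]$. Indeed, suppose that all its entries vanish at a point with values in a field. The last entry forces $y\ne0$. The elements $s_i=x_i/y$ then satisfy
$$s_1\varphi Zu=1,\qquad s_i=\sigma_is_1,\qquad y=f(s)=s_1^{d+1}\varphi .$$
So the last entry equals $u$, and $u\neq0$. This is a contradiction.

Identify $k(\sigma,Z,u)$ with $K$ by setting $t_1=1/(\varphi Zu)$ and $t_i=\sigma_it_1$. Then $1/f(t)=\varphi^d(Zu)^{d+1}$, so $v'$ and $w$ have the same last entry. The other entries of $v'$ are $-w_1/t_1$ and $w_i-\sigma_iw_1$. By Theorem C, $v'$ is not completable even over $R\otimes_kK$, where all the variables are units. ∎

**Remark.** The Hermite ring conjecture also fails for domains of characteristic zero. In Theorem A, replace $\mathbb F_p(a,b)$ by the discrete valuation ring $\mathbb Z[a,b]_{(p)}$ and localize at $(p,x,y)$. The row stays unimodular, and a completion would reduce to one over $R_0[T]$.

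## 4. What a completion implies in $K_0$

The Adams operations $\psi^j$ on $K_0$ are the additive maps determined by
$$\frac{z\,\lambda_z'(P)}{\lambda_z(P)}=\sum_{j\ge1}(-1)^{j-1}\psi^j[P]\,z^j,\qquad \lambda_z(P)=\sum_i[\Lambda^iP]z^i .$$
Put
$$D=\sum_{l=0}^d(-1)^{d-l}\binom dl\psi^{l+1}.$$

We recall some standard facts for a ring $C$; see [We, III.3]. Suppose $g\in GL_n(C((u)))$ has entries in $C[[u]]$. Its cokernel on $C[[u]]^n$ is a finitely generated projective $C$-module. The localization sequence gives a homomorphism
$$\beta:K_1(C((u)))\to K_0(C),\qquad \beta[g]=[\operatorname{coker}g].$$
It kills the image of $K_1(C[[u]])$. By the Bass–Heller–Swan theorem, it also kills the image of $K_1(C[u^{-1}])$.

For $P\oplus Q=C^n$, put $u_P=u\cdot1_P\oplus1_Q$. Then *$K_1(C((u)))$ is generated by the two images above and the classes $[u_P]$.* To see this, let $g$ be as above, and let $N$ be the nilpotent action of $u$ on $P=\operatorname{coker}g$. The endomorphism $u-N$ of $P[[u]]$ has the same cokernel as $g$. By the localization sequence, $[g]-[u-N]$ comes from $K_1(C[[u]])$. Finally, $u-N=u(1-u^{-1}N)$.

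**Lemma 4.1.** *For $g\in GL_{d+1}(C((u)))$,*
$$\sum_{i=0}^{d+1}(-1)^i\beta[\Lambda^ig]=-D(\beta[g]).$$

*Proof.* For any ring $B$ and $g\in GL_n(B)$, put
$$\theta(g)=(1+z)^{-n}\sum_i[\Lambda^ig]z^i\in K_1(B)[[z]],$$
with $K_1$ written additively. We have $\theta(gh)=\theta(g)+\theta(h)$ and $\theta(g\oplus1)=\theta(g)$. So $\theta$ is a homomorphism on $K_1(B)$, natural in $B$. We claim that on $K_1(C((u)))$,
$$\beta\theta(g)=\sum_{j\ge1}(-1)^{j-1}\psi^j(\beta[g])\,z^j. \tag{2}$$

Both sides are additive. By naturality, both vanish on the images of $K_1(C[[u]])$ and $K_1(C[u^{-1}])$. The map $\Lambda^iu_P$ acts as $u^a$ on $\Lambda^aP\otimes\Lambda^{i-a}Q$. Hence
$$\beta\theta(u_P)=\frac{z\lambda_z'(P)\lambda_z(Q)}{(1+z)^n}=\frac{z\lambda'_z(P)}{\lambda_z(P)} .$$
Since $\beta[u_P]=[P]$, this proves (2).

For $n=d+1$, equation (2) gives
$$\beta[\Lambda^ig]=\sum_{j=1}^i(-1)^{j-1}\binom{d+1}{i-j}\psi^j(\beta[g]).$$
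Take the alternating sum over $i$, and use $\sum_{m=0}^q(-1)^m\binom{d+1}m=(-1)^q\binom dq$. ∎

Now let $B$ be a finitely generated $k$-algebra with $A\subseteq B\subseteq R$, and put $U=\operatorname{Spec}B$. The function field of $U$ is $F$. The isomorphism $F\to L$, $s_i\mapsto t_i$, defines an $L$-point $\xi$ of $U_L$ lying over the generic point of $U$. So $U_L$ is smooth at $\xi$, with regular parameters
$$z_i=s_i-t_i\qquad(1\le i\le d).$$
Let $L_\xi$ be the skyscraper sheaf of length one at $\xi$. It has a class in $K_0(U_L)$.

**Proposition 4.2.** *If $w$ is completable over $B\otimes_kK$, then $[L_\xi]\in D\big(K_0(U_L)\big)$.*

*Proof.* Put $C=B\otimes_kL$, a Noetherian ring. The entries of $w$ lie in $C[u]$. A prime containing all of them cannot contain $y$. Where $y$ is invertible, the first $d$ entries are $yz_1,\dots,yz_d$. They cut out exactly $\xi$, since $\operatorname{Spec}B[1/y]\to\mathbb A^d$ is birational. At $\xi$ the last entry is $u$.

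So the entries of $w$ vanish only at the point $(\xi,u=0)$, where they form a regular system of parameters. The same holds over $C[[u]]$. Hence the Koszul complex $(\Lambda^\bullet C[[u]]^{d+1},\,w\wedge-)$ has cohomology $L_\xi$ in degree $d+1$ and no other cohomology.

Since $B\otimes_kK$ maps to $C((u))$, there is $g\in GL_{d+1}(C((u)))$ whose first column $ge_1$ is $w$. After multiplying the other columns by a power of $u$, we may assume that $g$ has entries in $C[[u]]$. Then $\Lambda^\bullet g$ is an injective chain map
$$(\Lambda^\bullet C[[u]]^{d+1},\,e_1\wedge-)\longrightarrow(\Lambda^\bullet C[[u]]^{d+1},\,w\wedge-).$$
Its source is acyclic. So its cokernel is a complex of finitely generated projective $C$-modules with cohomology $L_\xi$ in degree $d+1$ only. By Lemma 4.1,
$$(-1)^{d+1}[L_\xi]=\sum_i(-1)^i\beta[\Lambda^ig]=-D(\beta[g]).\qquad∎$$

## 5. Traces of Atiyah classes

The construction in this section is classical [Il]. We prove the properties that we need.

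Let $X$ be a projective $k$-variety and $Z$ an open subscheme of $X_L$. The derivations $\partial_i=\partial/\partial t_i$ act on $\mathcal O_Z$ and kill $\mathcal O_X$.

For $W\subseteq Z$ closed, let $K_0(Z\text{ on }W)$ be generated by the bounded complexes of vector bundles that are exact off $W$. The relations come from quasi-isomorphisms and short exact sequences. Since $Z$ is quasi-projective, this agrees with the group defined using perfect complexes [TT, §§2–3].

Let $P$ be such a complex, and fix $i$. On each member of an affine cover of $Z$, choose an additive map $\nabla_a:P\to P$ of degree zero with
$$\nabla_a(hm)=h\nabla_a(m)+\partial_i(h)m .$$
View $\nabla=(\nabla_a)$ as a cochain in the total Čech complex of additive endomorphisms of $P$, with differential $\delta$. The components of $\delta\nabla$ are the differences $\nabla_b-\nabla_a$ and the commutators of the $\nabla_a$ with the differential of $P$. These are $\mathcal O_Z$-linear. We obtain a hypercohomology class, independent of the choices,
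$$\kappa_i(P)=[\delta\nabla]\in H^1(Z,\mathcal End\,P).$$

If $c$ is a linear cocycle of degree $q$, then $\nabla\cup c-c\cup\nabla$ is a linear cochain. Its coboundary is $\delta\nabla\cup c-(-1)^qc\cup\delta\nabla$. In particular,
$$\kappa_i\kappa_j=-\kappa_j\kappa_i. \tag{3}$$

Since $\mathcal End\,P$ is exact off $W$, we have $H^d(Z,\mathcal End\,P)=H^d_W(Z,\mathcal End\,P)$. Applying the alternating trace $\mathcal End\,P\to\mathcal O_Z$, define
$$\tau_W(P)=\operatorname{tr}(\kappa_1\cdots\kappa_d)\in H^d_W(Z,\mathcal O_Z).$$
Write $\tau=\tau_Z$. The construction commutes with enlarging $W$, with restriction to open subsets, and with pullback along morphisms defined over $k$.

**Lemma 5.1.**

1. *$\tau_W$ is a homomorphism on $K_0(Z\text{ on }W)$.*
2. *$\tau_W(P)=0$ if $P$ is pulled back from $X$.*
3. *$\tau(\psi^j\alpha)=j^d\tau(\alpha)$ for $\alpha\in K_0(Z)$. Hence $\tau(D\alpha)=d!\,\tau(\alpha)$.*
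4. *If $X$ contains $U$ as an open subset, then $\tau_{\{\xi\}}(L_\xi)$ is the image of a generator under the canonical map $\operatorname{Ext}^d(L_\xi,\mathcal O)\to H^d_\xi(X_L,\mathcal O)$.*

*Proof.* (1) Given an exact sequence $0\to P'\to P\to P''\to0$, choose the $\nabla_a$ to preserve $P'$. Then $\kappa_1\cdots\kappa_d$ lifts to the complex of endomorphisms preserving $P'$. That complex is an extension of $\mathcal End\,P'\oplus\mathcal End\,P''$ by $\mathcal Hom(P'',P')$, so it is exact off $W$. On it, the trace is the sum of the traces on $P'$ and $P''$. This proves additivity. Since $\tau_W$ vanishes on exact complexes, mapping cones give invariance under quasi-isomorphisms.

(2) Take the global operator $\nabla=1\otimes\partial_i$. Then $\delta\nabla=0$.

(3) Let $E$ be a vector bundle. Newton's formula gives $\psi^j[E]=[V_+E]-[V_-E]$, where $V_\pm$ are direct sums of tensor products of exterior powers. For every invertible matrix $g$ over any ring,
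$$\operatorname{tr}V_+(g)-\operatorname{tr}V_-(g)=\operatorname{tr}(g^j).$$
Define linear maps $V'_\pm:\mathcal End\,E\to\mathcal End\,V_\pm E$ by $V_\pm(1+\varepsilon N)=1+\varepsilon V'_\pm(N)$, where $\varepsilon^2=0$. The operators $\nabla_a$ on $E$ induce operators on $V_\pm E$ by the Leibniz rule. Therefore $\kappa_i(V_\pm E)=V_\pm'(\kappa_i(E))$.

Apply the trace identity to $g=(1+\varepsilon_1N_1)\cdots(1+\varepsilon_dN_d)$, where the $\varepsilon_i$ are commuting variables of square zero. The coefficient of $\varepsilon_1\cdots\varepsilon_d$ gives
$$\operatorname{tr}\prod_iV'_+(N_i)-\operatorname{tr}\prod_iV'_-(N_i)=\sum_\gamma\operatorname{tr}\big(N_{\gamma(1)}\cdots N_{\gamma(d)}\big).$$
Here $\gamma$ runs through a list of $j^d$ permutations, with repetitions, because each $N_i$ is taken from one of the $j$ copies of $g$.

This is an identity of sheaf maps $(\mathcal End\,E)^{\otimes d}\to\mathcal O_Z$. Apply it to the cup product of $\kappa_1(E),\dots,\kappa_d(E)$. The left side gives $\tau(\psi^j[E])$. Each term on the right gives
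$$\operatorname{sgn}(\gamma)\operatorname{tr}(\kappa_{\gamma(1)}\cdots\kappa_{\gamma(d)}),$$
which equals $\tau(E)$ by equation (3). This proves the first formula. The second follows from $\sum_l(-1)^{d-l}\binom dl(l+1)^d=d!$.

(4) By excision we may work on a small affine neighbourhood of $\xi$. Take for $P$ the Koszul resolution of $L_\xi$, with differential $\sum_j z_j\iota_j$, where the $\iota_j$ are the contractions. Let $\nabla$ act by $\partial_i$ on coordinates. As $\partial_iz_j=-\delta_{ij}$, we get $\kappa_i=\pm\iota_i$.

So, up to sign, $\kappa_1\cdots\kappa_d$ sends the basis element of $\Lambda^d$ to $1\in\Lambda^0$. It is the image of a generator of $H^d(P^\vee)=\operatorname{Ext}^d(L_\xi,\mathcal O)$ under the map $P^\vee\to\mathcal End\,P$ induced by $\mathcal O\to P$. The composite of that map with the trace is the projection $P^\vee\to\mathcal O$. On $H^d_\xi$, this projection induces the canonical map. ∎

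## 6. The class of the generic point

We use three published results.

**(F) Flattening** [RG, I, Théorème 5.2.2]. Let $X$ and $Q$ be $k$-varieties, and let $\mathcal G$ be a coherent sheaf on $X\times Q$ that is flat over a dense open set $V\subseteq X$. There is a blow-up $X'\to X$, with centre disjoint from $V$, such that the strict transform of $\mathcal G$ is flat over $X'$. The strict transform is the pullback modulo sections supported over the exceptional divisor.

If $Q$ is smooth, a coherent sheaf on $X'\times Q$ that is flat over $X'$ is perfect. Indeed, its $(\dim Q)$-th syzygy is flat over $X'$ and locally free on the fibres, hence locally free.

**(P) Projective bundle theorem with supports** [TT, Theorems 4.1 and 7.3]. For a closed subset $W$ of a variety $Y$, the group $K_0(Y\times\mathbb P^d\text{ on }W\times\mathbb P^d)$ is generated by classes from $K_0(Y\text{ on }W)$ twisted by powers of $\mathcal O_{\mathbb P^d}(1)$.

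**(D) Duality** [Ha]. Let $Z$ be a projective variety of dimension $d$ over $L$, with dualizing sheaf $\omega_Z$, and let $\xi$ be a smooth $L$-point. Then the composite $\operatorname{Ext}^d(L_\xi,\omega_Z)\to H^d(Z,\omega_Z)\to L$, where the second map is the trace, is an isomorphism. This is the compatibility of traces for $\xi\to Z\to\operatorname{Spec}L$. On a normal $k$-variety, the dualizing sheaf consists of the $d$-forms that are regular in codimension one. It commutes with extension of the base field.

**Proposition 6.1.** *Let $B$, $U$ and $\xi$ be as in §4. Then $[L_\xi]\notin D\big(K_0(U_L)\big)$.*

*Proof.* Suppose $[L_\xi]=D\alpha$.

**Step 1: extend $\alpha$ to a compactification.** Let $X$ be a projective closure of $U$. The hyperplane at infinity cuts out an effective Cartier divisor $W$ with complement $U$.

Write $\alpha$ as a difference of two vector bundles. Spread them out to vector bundles on $U\times S$, where $S$ is a dense open subset of $\operatorname{Spec}k[t_1,\dots,t_d]$. Extend these to coherent sheaves on $X\times S$, and apply (F) with $V=U$. Replace $X$ by the blow-up and $W$ by its pullback. The strict transforms are perfect. So $\alpha$ is now the restriction of a class $\bar\alpha\in K_0(X_L)$.

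**Step 2: the error term lies on the boundary.** Write $[L_\xi]-D\bar\alpha=[E]-[E']$, with $E,E'$ vector bundles on $X_L$. This class vanishes on the affine scheme $U_L$. After adding a trivial bundle to both, we may assume $E|_{U_L}\cong E'|_{U_L}$.

For large $n$, this isomorphism extends to a map $E(-nW)\to E'$. Consider the complexes, in degrees $-1$ and $0$,
$$P_1=[E(-nW)\to E],\qquad P_2=[E(-nW)\to E'].$$
They are exact off $W_L$, and
$$[L_\xi]=D\bar\alpha+[P_1]-[P_2]\quad\text{in }K_0(X_L). \tag{4}$$

**Step 3: the boundary terms vanish on a modification.** We find a projective birational $k$-morphism $\pi:Y\to X$, with $Y$ normal, such that
$$\pi^*\tau_{W_L}(P_j)=0\quad\text{in }H^d_{\pi^{-1}W_L}(Y_L,\mathcal O),\qquad j=1,2. \tag{5}$$

After shrinking $S$, spread $P_j$ out to a map of vector bundles $\mathcal E_j\to\mathcal F_j$ on $X\times S$ that is an isomorphism on $U\times S$. This map is injective, since $X\times S$ is integral.

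Extend $\mathcal F_j$ to a coherent sheaf $\overline{\mathcal F}_j$ on $X\times\mathbb P^d$. The subsheaf $\mathcal E_j$ on $X\times S$ and the whole of $\overline{\mathcal F}_j$ on $U\times\mathbb P^d$ agree on the overlap. Glue them, and extend the result to a coherent subsheaf $\overline{\mathcal E}_j\subseteq\overline{\mathcal F}_j$ on $X\times\mathbb P^d$.

By generic flatness, (F) applies to the direct sum of these four sheaves. Let $Y$ be the normalization of the resulting blow-up, and pull the strict transforms back to $Y\times\mathbb P^d$. We get two maps between sheaves flat over $Y$, hence two perfect complexes on $Y\times\mathbb P^d$. They are exact over $\pi^{-1}U$. Their restrictions to $Y_L$ are the complexes $\pi^*P_j$, since the strict transform of a vector bundle is its pullback.

The bundle $\mathcal O_{\mathbb P^d}(1)$ becomes trivial on $Y_L$. So (P) shows that the class of $\pi^*P_j$ in $K_0(Y_L\text{ on }\pi^{-1}W_L)$ comes from $K_0(Y\text{ on }\pi^{-1}W)$. Now (5) follows from parts 1 and 2 of Lemma 5.1.

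**Step 4: pair with $\omega$.** Let $o\in U$ be the closed point given by $\mathfrak m\cap B$. If $\omega$ has a pole along a prime divisor of $Y$, then the valuation of that divisor lies in $\Delta$. By Proposition 2.2, this valuation is nonnegative on $B$ and positive on $\mathfrak m\cap B$. So $\pi$ maps the divisor to $o$.

There are finitely many such divisors. Let $I\subset\mathcal O_X$ be a sufficiently high power of the ideal of $o$, and put $J=I\mathcal O_Y$. Then multiplication by $\omega$ maps $J$ into $\omega_Y$.

The sheaf $\mathcal O_X/I$ has finite support and $d\ge2$. So $H^d(X_L,I_L)\to H^d(X_L,\mathcal O)$ is bijective. Let $\rho$ be the composite
$$H^d(X_L,\mathcal O)\cong H^d(X_L,I_L)\xrightarrow{\ \pi^*\ }H^d(Y_L,J_L)\xrightarrow{\ \omega\ }H^d(Y_L,\omega_{Y_L})\longrightarrow L .$$

Let $\Sigma\subset X_L$ be closed and disjoint from $o_L$. Then $I_L$ is the unit ideal near $\Sigma$, and $J_L$ is the unit ideal near $\pi^{-1}\Sigma$. Therefore the map $H^d_\Sigma(X_L,\mathcal O)\to L$ induced by $\rho$ is
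$$H^d_\Sigma(X_L,\mathcal O)\xrightarrow{\ \pi^*\ }H^d_{\pi^{-1}\Sigma}(Y_L,\mathcal O)\xrightarrow{\ \omega\ }H^d_{\pi^{-1}\Sigma}(Y_L,\omega_{Y_L})\longrightarrow L .$$

Taking $\Sigma=W_L$ and using (5), we get $\rho\tau(P_1)=\rho\tau(P_2)=0$.

Now take $\Sigma=\{\xi\}$. The point $\xi$ lies over the generic point of $X$. So $\pi$ is an isomorphism near $\xi$, and $\omega$ generates the dualizing sheaf there. By Lemma 5.1(4) and (D), we get $\rho\tau(L_\xi)\ne0$.

Finally, apply $\rho\tau$ to equation (4). By Lemma 5.1(3),
$$0\ne\rho\tau(L_\xi)=\rho\tau(D\bar\alpha)=d!\,\rho\tau(\bar\alpha).$$
This is impossible, because $L$ has characteristic $p\le d$. ∎

*Proof of Theorem C.* A completion of $w$ and its inverse involve only finitely many elements of $R$. So they are defined over $B\otimes_kK$ for some finitely generated $k$-algebra $B$ with $A\subseteq B\subseteq R$. Propositions 4.2 and 6.1 then give a contradiction. ∎

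## References

- [Ab] A. Abedelfatah, *On stably free modules over Laurent polynomial rings*, arXiv:1012.3540.
- [BC] J. Brewer, D. Costa, *Projective modules over some non-Noetherian polynomial rings*, J. Pure Appl. Algebra 13 (1978).
- [BE] S. Bloch, H. Esnault, *An additive version of higher Chow groups*, Ann. Sci. École Norm. Sup. 36 (2003).
- [CL] T. Coquand, H. Lombardi, *Hidden constructions in abstract algebra, Krull Dimension, Going Up, Going Down*, 2001; arXiv, December 2017.
- [CLQ] T. Coquand, H. Lombardi, C. Quitté, *Generating non-Noetherian modules constructively*, Manuscripta Math. 115 (2004).
- [GG] D. Garg, A. Gupta, *A generalization of Rao's theorem to graded R-subalgebras of R[t]*, arXiv:2506.18836.
- [Gu] A. Gupta, *On the existence of unimodular elements and cancellation of projective modules over noetherian and non-noetherian rings*, arXiv:1411.0369.
- [Ha] R. Hartshorne, *Residues and Duality*, Lecture Notes in Math. 20, 1966.
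- [He] R. Heitmann, *Generating non-Noetherian modules efficiently*, Michigan Math. J. 31 (1984).
- [Il] L. Illusie, *Complexe cotangent et déformations I*, Lecture Notes in Math. 239, 1971.
- [Ke] S. Kelly, *Some explicit counter-examples to Weibel's conjecture*, arXiv:2608.16066.
- [KS] M. Kerz, F. Strunk, *On the vanishing of negative homotopy K-theory*, J. Pure Appl. Algebra 221 (2017).
- [La] T. Y. Lam, *Serre's Problem on Projective Modules*, Springer, 2006.
- [Mu] D. Mumford, *Rational equivalence of 0-cycles on surfaces*, J. Math. Kyoto Univ. 9 (1969).
- [Q] D. Quillen, *Projective modules over polynomial rings*, Invent. Math. 36 (1976).
- [R1] R. A. Rao, *The Bass–Quillen conjecture in dimension three but characteristic ≠ 2, 3 via a question of Suslin*, Invent. Math. 93 (1988).
- [R2] R. A. Rao, *On completing unimodular polynomial vectors of length three*, Trans. Amer. Math. Soc. 325 (1991).
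- [RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).
- [Ro] M. Roitman, *On stably extended projective modules over polynomial rings*, Proc. Amer. Math. Soc. 97 (1986).
- [S1] A. A. Suslin, *On the structure of the special linear group over polynomial rings*, Math. USSR Izv. 11 (1977).
- [S2] A. A. Suslin, *Mennicke symbols and their applications in the K-theory of fields*, in Lecture Notes in Math. 966, 1982.
- [TT] R. Thomason, T. Trobaugh, *Higher algebraic K-theory of schemes and of derived categories*, in The Grothendieck Festschrift III, 1990.
- [We] C. Weibel, *The K-book*, Amer. Math. Soc., 2013.
- [Y1] I. Yengui, *The Hermite ring conjecture in dimension one*, J. Algebra 320 (2008).
- [Y2] I. Yengui, *Stably free modules over R[X] of rank > dim R are free*, Math. Comp. 80 (2011).
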